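\documentclass{amsproc}
\usepackage{amssymb,mathrsfs}
\allowdisplaybreaks
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\nd}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\SD}{\mathscr{D}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\RE}{\operatorname{Re}}
\def\sumx{\sideset{}{^\star}\sum}
\def\sumd{\sideset{}{^\delta}\sum}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[The Sixth Moment around Special Points]{An Explicit Formula for the Sixth Moment of Maass Form $L$-Functions around Special Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
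\subjclass[2020]{11M41, 11F72, 11M06}
\keywords{sixth moment, special points, Kuznetsov trace formula, Voronoi summation formula.}

\begin{abstract}
Let $u_j$ be the Hecke--Maass cusp forms for $\SL_2(\BZ)$, with spectral parameters $t_j$. We evaluate the smoothed sixth moment of $L(1/2+it_j+iv,u_j)$ over $t_j\asymp T$, with $v$ averaged against a fixed weight, up to an error $o(T)$. This is less than the square root of the size of the family. The formula has three terms: the conjectured main term, a sixth moment of the Riemann zeta function, and a series of Motohashi type over the Maass spectrum. Thus the moment conjecture holds with square-root error for odd forms, while for even forms this error term is equivalent to the sixth moment hypothesis for $\zeta(s)$. We prove the same formula for the second moment of $\GL_3\times\GL_2$ $L$-functions, and asymptotics for both moments on $T<t_j\leqslant T+M$ for $M>T^{1/2+\ep}$.
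\end{abstract}
\maketitle

\section{Introduction}

Fix an orthonormal basis $\{u_j\}$ of Hecke--Maass cusp forms for $\SL_2(\BZ)$. Write $1/4+t_j^2$ ($t_j>0$) and $\lambda_j(n)$ for the Laplace and Hecke eigenvalues of $u_j$, and $\rho_j(1)$ for the coefficient of $\sqrt y K_{it_j}(2\pi y)e(x)$ in its Fourier expansion. The harmonic weights are
\[
\omega_j=\frac{|\rho_j(1)|^2}{\cosh\pi t_j},\qquad \omega(t)=\frac1{|\zeta(1+2it)|^2}.
\]
A superscript $\delta$ restricts a sum to even forms ($\delta=0$) or to odd forms ($\delta=1$).

At the special point $1/2+it_j$, which arises in the work of Phillips and Sarnak \cite{PS}, the conductor of $L(s,u_j)$ drops from $t_j^2$ to $t_j$. The large sieve inequalities for $\lambda_j(n)n^{it_j}$ of Deshouillers--Iwaniec \cite{DI}, Luo \cite{Luo1}, and Qi--Qiao \cite{QQ} are tools for the moments at these points. For a Hecke--Maass cusp form $\phi$ for $\SL_3(\BZ)$, Young \cite{You} proved
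\begin{equation}\label{eq:Young}
\sum_{t_j\leqslant T}|L(\tfrac12+it_j,u_j)|^6\ll T^{2+\ep},\qquad
\sum_{t_j\leqslant T}|L(\tfrac12+it_j,\phi\times u_j)|^2\ll T^{2+\ep},
\end{equation}
and Qi \cite{Qi} obtained the bound $T^{3/2+\ep}$ for the latter sum over $T<t_j\leqslant T+\sqrt T$. See \cite{CL2,Li} for higher degree. These results are upper bounds.

The closest asymptotic formula is that of Chandee and Li \cite{CL1} for the sixth moment on $\Gamma_1(q)$, the level analogue of our family. Following Conrey, Iwaniec, and Soundararajan \cite{CIS}, they include a short average on the critical line. They save $q^{1/4}$, the eighth root of the size of the family. With a similar average, we determine the moments in \eqref{eq:Young} beyond the square root. The outcome resembles Motohashi's formula for the fourth moment of $\zeta(s)$ \cite{Mot}.

Fix $w\in C_c^\infty(0,\infty)$ and an even entire function $g_0$ such that $g_0(v)\ll_A e^{-A|v|}$ on every horizontal strip, for every $A$ (a Gaussian, say). Assume that both are non-negative on the real line and not identically zero.

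\begin{thm}\label{thm:sixth}
Let $g(v)=g_0(v)\cosh^6\pi v$. There are constants $c_j^\pm\ll_A t_j^{-A}$, depending on $w,g,\delta$, such that as $T\to\infty$,
\begin{equation}\label{eq:sixth}
\begin{split}
\sumd_j\omega_j w\Big(\frac{t_j}T\Big)&\int_\BR g(v)|L(\tfrac12+it_j+iv,u_j)|^6\nd v
=\frac1{\pi^2}\int w\Big(\frac tT\Big)P_\delta(\log t)\,t\nd t\\
&-(1-\delta)\mathcal E(T)+T\sum_{j=1}^\infty\big(c_j^+T^{it_j}+c_j^-T^{-it_j}\big)+o(T),
\end{split}
\end{equation}
where
\begin{equation}\label{eq:E}
\mathcal E(T)=\frac2\pi\iint w\Big(\frac tT\Big)g(v)\,\omega(t)\,\big|\zeta(\tfrac12+iv)\zeta(\tfrac12+iv+2it)\big|^6\nd v\nd t .
\end{equation}
Here $P_\delta$ is the polynomial predicted by the recipe of \cite{CFKRS} and defined in \eqref{eq:P}. It has degree $9$ and leading coefficient $\frac{42}{9!\,\zeta(3)}\int g(v)\nd v$.
\end{thm}

Let $R_\delta(T)$ be the left side of \eqref{eq:sixth} minus the first term on the right. The recipe predicts $R_\delta(T)\ll T^{1+\ep}$. The two parities behave differently.

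\begin{cor}\label{cor}
For odd forms, $R_1(T)\ll T$. For even forms, $R_0(T)\sim-\mathcal E(T)$ and
\[
T\log^7T\ll -R_0(T)\ll T^{5/4+\ep}
\]
for large $T$. Moreover, for any $\theta\geqslant1$, the bound $R_0(T)\ll T^{\theta+\ep}$ holds if and only if $\int_0^T|\zeta(1/2+it)|^6\nd t\ll T^{\theta+\ep}$.
\end{cor}

For recent work on the last integral, see \cite{dFP}. The cuspidal analogue of Theorem \ref{thm:sixth} is as follows.

\begin{thm}\label{thm:cusp}
Let $L(s,\phi)$ have gamma factor $\prod_{\kappa=1}^3\Gamma_\BR(s+\alpha_\kappa)$, and let $g(v)=g_0(v)\prod_\kappa|\cos\pi(\alpha_\kappa+iv)|^2$. Then \eqref{eq:sixth} and \eqref{eq:E} hold with $L(s,u_j)^3$, $\zeta(s)^3$, and $P_\delta(\log t)$ replaced by $L(s,\phi\times u_j)$, $L(s,\phi)$, and $a_1\log t+a_0+a_{-1}/t$. Here $a_1,a_0,a_{-1}$ are constants, and
\[
a_1=\frac{3}{\zeta(3)}\operatorname*{Res}_{s=1}L(s,\phi\times\tilde\phi)\int g(v)\nd v .
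\]
\end{thm}

On short intervals, we obtain asymptotic formulae down to the barrier $M=\sqrt T$ discussed in \cite{Qi,QQ}.

\begin{thm}\label{thm:short}
In the notation of Theorem \ref{thm:sixth},
\[
\sumd_{t_j\leqslant T}\omega_j\int_\BR g(v)|L(\tfrac12+it_j+iv,u_j)|^6\nd v=\frac1{\pi^2}\int_0^TP_\delta(\log t)\,t\nd t+O(T^{3/2+\ep}),
\]
and likewise in the setting of Theorem \ref{thm:cusp}. In particular, both moments have asymptotic formulae on $T<t_j\leqslant T+M$ for $T^{1/2+\ep}<M\leqslant T$.
\end{thm}

The average over $v$ is essential to our proof, and we make no claim at the single point $v=0$. We do not pass below $M=\sqrt T$, nor do we prove that some $c_j^\pm$ is non-zero.

\subsection*{Setup}

Let $\Pi,\Pi'$ be automorphic forms for $\SL_3(\BZ)$, with coefficients $A(k,m)$, $A'(l,n)$ and parameters $\alpha=(\alpha_\kappa)$, $\beta=(\beta_\nu)$, each of sum zero. There are two cases.
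\begin{itemize}
\item[(C)] $\Pi=\phi$ and $\Pi'=\tilde\phi$. Then $\beta=-\alpha$ and $|\RE\alpha_\kappa|<1/2$.
\item[(E)] $\Pi,\Pi'$ are Eisenstein series, with $L(s,\Pi)=\prod\zeta(s+\alpha_\kappa)$ and $L(s,\Pi')=\prod\zeta(s+\beta_\nu)$. The parameters are fixed and $O(\ep)$, and the nine sums $\alpha_\kappa+\beta_\nu$ are distinct and non-zero.
\end{itemize}
Put
\[
\chi_\delta(s)=\frac{\Gamma_\BR(1-s+\delta)}{\Gamma_\BR(s+\delta)},\qquad \mathcal X(z,t)=\chi_\delta(\tfrac12+z)\chi_\delta(\tfrac12+z+2it),
\]
\[
\mathcal Z(\alpha,\beta)=\frac{\prod_{\kappa,\nu}\zeta(1+\alpha_\kappa+\beta_\nu)}{\zeta(3+\sum\alpha_\kappa+\sum\beta_\nu)},
\]
the last for arbitrary triples. For $I,J\subset\{1,2,3\}$ with $|I|=|J|$, let
\[
Y_{I,J}(v,t)=\mathcal Z(\alpha_{I^c}\cup-\beta_J,\ \beta_{J^c}\cup-\alpha_I)\prod_{\kappa\in I}\mathcal X(\alpha_\kappa+iv,t)\prod_{\nu\in J}\mathcal X(\beta_\nu-iv,-t).
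\]
The sum $Y(v,t)$ of these twenty terms is holomorphic near $\alpha=\beta=0$ by \cite[\S2.5]{CFKRS}. The polynomial $P_\delta$ is defined by the expansion (see \S\ref{sec:end})
\begin{equation}\label{eq:P}
\int g(v)Y(v,t)\big|_{\alpha=\beta=0}\nd v=P_\delta(\log t)+O(t^{-2+\ep}).
\end{equation}

Call an entire function $\CV(s,v)$ \emph{admissible} if it is $O_A((1+|s|+|v|)^{-A})$ for bounded $\RE s$ and $\operatorname{Im}v$, and if, in case (E), it vanishes on each of the hyperplanes
\begin{equation}\label{eq:zeros}
s+iv+\alpha_\kappa=\tfrac12,\qquad s-iv+\beta_\nu=\tfrac12,\qquad 2s+\alpha_\kappa+\beta_\nu=0.
\end{equation}
For $x,y\in\BR^\times$, define
\begin{equation}\label{eq:V}
V(x,y)=\frac{\sgn(xy)^\delta}{2\pi i}\int_\BR\int_{(1)}\CV(s,v)|x|^{-s-iv}|y|^{-s+iv}\frac{\mathrm ds}s\nd v .
\end{equation}
Shifting both contours gives
\begin{equation}\label{eq:Vbound}
(x\partial_x)^a(y\partial_y)^bV(x,y)\ll_{a,b,A}(1+|xy|)^{-A}(|x/y|+|y/x|)^{-A}.
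\end{equation}
Throughout, $\tau=t/\pi$ and $\lambda_t(n)=\sum_{ab=n}(a/b)^{it}$. The approximate functional equation will lead to
\[
\mathcal L(t,\lambda)=\sum_{k,l,m,n\geqslant1}\frac{A(k,m)A'(l,n)\lambda(m)\lambda(n)}{(k^2m)^{1/2+it}(l^2n)^{1/2-it}}V\Big(\frac{k^2m}{\tau^{3/2}},\frac{l^2n}{\tau^{3/2}}\Big).
\]
For $\sqrt T\leqslant M\leqslant T$, say that $h$ is of \emph{type $(T,M)$} if it is supported on an interval of length $O(M)$ on which $t\asymp T$, and $h^{(a)}\ll_aM^{-a}$ for all $a\geqslant 0$. We shall study
\[
\varSigma(h)=\sumd_j\omega_jh(t_j)\mathcal L(t_j,\lambda_j)+\frac{2(1-\delta)}\pi\int\omega(t)h(t)\mathcal L(t,\lambda_t)\nd t .
\]

\subsection*{Strategy for the Proof of the Theorems}

Define
\begin{equation}\label{eq:R}
\begin{split}
\mathcal R(h)=\frac1{\pi^2}\iint h(t)\,t\,\bigg(&\operatorname*{Res}_{s=0}\frac{\CV(s,v)\tau^{3s}L(1+2s,\Pi\times\Pi')}{s\,\zeta(3+6s)}\\
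&+\CV(0,v)\sum_{|I|=|J|=1}Y_{I,J}(v,t)\bigg)\nd v\nd t,
\end{split}
\end{equation}
where the sum over $I,J$ is omitted in case (C).

\begin{prop}\label{prop:long}
Let $\CV$ be admissible and $h(t)=w(t/T)$. There are $c_j^\pm\ll_At_j^{-A}$, independent of $T$, such that
\[
\varSigma(h)=\mathcal R(h)+T\sum_j\big(c_j^+T^{it_j}+c_j^-T^{-it_j}\big)+o(T).
\]
\end{prop}

\begin{prop}\label{prop:short}
Let $\CV$ be admissible and $h$ of type $(T,M)$. Then
\[
\varSigma(h)=\mathcal R(h)+O(T^{3/2+\ep}).
\]
\end{prop}

Proofs of upper bounds remove the variables $k,l$ by Cauchy's inequality. We keep them, and extend an identity of Luo to accommodate them (Lemma \ref{lem:Luo}). They then appear as the greatest common divisors in a complete sum modulo $r$, on which the Voronoi formula acts as a finite Fourier transform. After two applications of Voronoi, the whole exponential sum collapses to one Kloosterman sum $S(q,m+n;c)$ of level one. The zero frequency $m=n=0$ is an exact quotient of zeta functions. For $M=T$ the other frequencies are essentially bounded, and a second application of Kuznetsov produces the terms $T^{1\pm it_j}$.

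\subsection*{Notation}

We write $e(x)=\exp(2\pi ix)$ and $\Gamma_\BR(s)=\pi^{-s/2}\Gamma(s/2)$. A quantity is negligible if it is $O_A(T^{-A})$ for every $A$. The small number $\ep$ may change from line to line. Implied constants may depend on $\ep$, on $\Pi,\Pi'$, and on the fixed weights. We fix $\varpi\in C_c^\infty(-1,1)$ equal to $1$ near $0$.

\section{Preliminaries}

\subsection{Exponential Sums}

Let $S(m,n;c)$ be the Kloosterman sum. The case $k=l=1$ of the next lemma is Luo's identity \cite[\S3]{Luo2}; see also \cite{IL,QQ}.

\begin{lem}\label{lem:Luo}
For $c,k,l\geqslant1$ and $m,n\in\BZ$,
\[
S(m,n;c)\,e\Big(\frac{k^2m+l^2n}{ckl}\Big)=\sum_{qr=ckl}\ \sum_{\substack{a\,(\mathrm{mod}\,r)\\(a,r)=k,\ (q-a,r)=l}}e\bigg(\frac{m\,\overline{a/k}}{r/k}+\frac{n\,\overline{(q-a)/l}}{r/l}\bigg).
\]
\end{lem}

\begin{proof}
Consider the $\SL_2(\BZ)$-orbits of pairs $\mathbf v,\mathbf w$ of primitive vectors in $\BZ^2$ with $\det(\mathbf v,\mathbf w)=c$. The representatives $\mathbf v=(1,0)$, $\mathbf w=(b,c)$ parametrize them by $b\in(\BZ/c\BZ)^\times$. Alternatively, move $\mathbf u=k\mathbf v+l\mathbf w$ to $(0,q)$ with $q\geqslant1$. Then $k\mathbf v=(r,a)$ and $l\mathbf w=(-r,q-a)$, so the orbits are parametrized by the triples $(q,r,a)$ on the right.

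Choose integral $\mathbf v^*,\mathbf w^*$ with $\det(\mathbf v,\mathbf v^*)=\det(\mathbf w,\mathbf w^*)=1$. Modulo $1$, the numbers $-\det(\mathbf v^*,\mathbf u)/\det(\mathbf v,\mathbf u)$ and $\det(\mathbf w^*,\mathbf u)/\det(\mathbf w,\mathbf u)$ depend only on the orbit. Computing them in both parametrizations gives
\[
\frac{\overline{a/k}}{r/k}\equiv\frac bc+\frac k{cl},\qquad \frac{\overline{(q-a)/l}}{r/l}\equiv\frac{\bar b}c+\frac l{ck}\pmod1.\qedhere
\]
\end{proof}

\subsection{Kuznetsov Trace Formula}

Put $\lambda_j(-n)=(-1)^\delta\lambda_j(n)$ if $u_j$ has parity $\delta$, and $\lambda_t(-n)=\lambda_t(n)$. Let $f$ be even, and holomorphic and $O((1+|t|)^{-4})$ on $|\operatorname{Im}t|\leqslant1$. For $m,n\geqslant1$, we have (\cite{Kuz}, \cite[Theorems 2.2, 2.4]{Mot})
\begin{multline}\label{eq:Kuz}
\sum_j\omega_jf(t_j)\lambda_j(m)\lambda_j(\pm n)+\frac1\pi\int_\BR\omega(t)f(t)\lambda_t(m)\lambda_t(n)\nd t\\
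=\frac{\mathbf 1_{m=\pm n}}{\pi^2}\int_\BR f(t)\,t\tanh\pi t\nd t+\sum_c\frac{S(m,\pm n;c)}cH^\pm\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{multline}
Here $H^+(x)=\frac{2i}\pi\int J_{2it}(x)f(t)\,t\nd t/\cosh\pi t$, and $H^-$ is the same with $I_{2it}$ in place of $J_{2it}$. By the Mehler--Sonine integrals,
\begin{equation}\label{eq:MS}
H^\pm(x)=\frac2{\pi^2}\int_\BR\cos\Big(\frac x2(e^\rho\pm e^{-\rho})\Big)\int_\BR f(t)e^{2it\rho}\,t\tanh\pi t\nd t\nd\rho .
\end{equation}

\begin{lem}\label{lem:Kuz}
Let $h$ be of type $(T,M)$, let $m,n,\varUpsilon,1/\varUpsilon\leqslant T^2$, and put $f(t)=h(t)\varUpsilon^{-2it}+h(-t)\varUpsilon^{2it}$. Then \eqref{eq:Kuz} and \eqref{eq:MS} hold up to a negligible error, with the $c$-sum truncated at any $C$ such that $\sqrt{mn}(\varUpsilon+1/\varUpsilon)\leqslant C\leqslant T^{10}$.
\end{lem}

\begin{proof}
Multiply the Fourier transform of $h$ by $\varpi$. This changes $h$ negligibly in every Schwartz seminorm. The new function is entire and $O(T^{O(1)}(1+|t|)^{-4})$ on $|\operatorname{Im}t|\leqslant1$, so \eqref{eq:Kuz} applies to it. Shifting to $\operatorname{Im}t=-3/8$ gives $H^\pm(x)\ll T^{O(1)}x^{3/4}$ for $x\leqslant1$. By Weil's bound, the terms $c>T^B$ are $O(T^{-A})$ for $B$ large. In all other terms we may return to $h$.

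Now translate $\rho$ by $\log\varUpsilon$ in \eqref{eq:MS}. Up to a negligible error,
\begin{equation}\label{eq:H}
H^\pm(x)=\frac4{\pi^2}\iint h(t)\,t\,\varpi(\rho)e(\rho\tau)\cos\Big(\frac x2\big(\varUpsilon e^\rho\pm\varUpsilon^{-1}e^{-\rho}\big)\Big)\nd t\nd\rho .
\end{equation}
Partial integration in $\rho$ shows that this is negligible unless $x(\varUpsilon+1/\varUpsilon)\gg T$. This removes $C<c\leqslant T^B$.
\end{proof}

\subsection{Sums of Kloosterman Sums}

For $F\in C^\infty(0,\infty)$, put $\|F\|_k=\max_{a\leqslant k}\sup_\xi(\xi+1/\xi)^{10}|(\xi\partial_\xi)^aF(\xi)|$.

\begin{lem}\label{lem:Kl}
Suppose that all $\|F\|_k$ are finite. For $q\geqslant1$, $n\ne0$, and $U>0$,
\[
\sum_c\frac{S(q,n;c)}cF\Big(\frac{c^2}U\Big)=\sum_j\big(b_j^+U^{it_j}+b_j^-U^{-it_j}\big)+E(U),
\]
where the $b_j^\pm$ do not depend on $U$, and $E(U)\to0$ as $U\to\infty$. For $k$ large in terms of $A$, we have $b_j^\pm\ll(qn)^2t_j^{-A}\|F\|_k$ and $E(U)\ll(qn)^2(1+1/U)\|F\|_k$.
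\end{lem}

\begin{proof}
Let $\tilde F$ be the Mellin transform of $F$, and let $B=U/4\pi^2q|n|$. We use Kuznetsov's sum formula \cite[Theorems 2.3, 2.5]{Mot}, with the Bessel transforms in Mellin--Barnes form. It expresses our sum as the left side of \eqref{eq:Kuz}, with indices $q,n$ and
\[
f(t)=\frac1{4\pi i}\int_{(1/8)}\tilde F(s)B^s\,\Gamma(s+it)\Gamma(s-it)\cdot\begin{cases}\cos\pi s\nd s,&n>0,\\ \cosh\pi t\nd s,&n<0,\end{cases}
\]
plus, if $n>0$, a sum over holomorphic forms. The weight $\ell\geqslant12$ contributes
\[
O\bigg(qn\ell\,\bigg|\int_{(1/8)}\tilde F(s)B^s\frac{\Gamma((\ell-1)/2+s)}{\Gamma((\ell+1)/2-s)}\nd s\bigg|\bigg).
\]
Shift all contours to $\RE s=-3/4$. The new integrals are $O(B^{-3/4}(1+|t|)^{-5/2}\|F\|_k)$ and $O(B^{-3/4}\ell^{-5/2}\|F\|_k)$, and these are summable over the spectrum. The poles $s=\pm it$ contribute $\frac12\tilde F(\pm it)\Gamma(\pm2it)\cosh(\pi t)B^{\pm it}$ to $f(t)$. On the discrete spectrum this gives the $b_j^\pm$. On the continuous spectrum it is integrable against $\omega(t)$, and the integral tends to $0$ by the Riemann--Lebesgue lemma.
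\end{proof}

\subsection{Voronoi Summation Formula}

We recall from \cite{Gol} that
\begin{gather}
\label{eq:Hecke} A(k,m)=\sum_{d\mid(k,m)}\mu(d)A(k/d,1)A(1,m/d),\\
\label{eq:RS} \sum_{k,m}\frac{A(k,m)\lambda_j(m)}{(k^2m)^s}=L(s,\Pi\times u_j),\quad
\sum_{k,m}\frac{A(k,m)A'(k,m)}{(k^2m)^s}=\frac{L(s,\Pi\times\Pi')}{\zeta(3s)}.
\end{gather}
By \eqref{eq:Hecke} and Rankin--Selberg theory (trivially in case (E)),
\begin{equation}\label{eq:L2}
\sum_{k\leqslant K}\sum_{m\leqslant N}|A(k,m)|^2\ll(KN)^{1+\ep}.
\end{equation}
For $\eta\in\{0,1\}$ and $0<\RE s<1$, we have
\begin{equation}\label{eq:Tate}
\int_\BR\sgn(x)^\eta|x|^{-s}e(\theta x)\nd x=(i\sgn\theta)^\eta\chi_\eta(s)|\theta|^{s-1}.
\end{equation}
Put $\gamma_\eta(s)=\prod_\kappa i^\eta\chi_\eta(s+\alpha_\kappa)$. This is bounded on $\RE s=1/2$, because $\sum\alpha_\kappa=0$. For $f\in C_c^\infty(\BR^\times)$, the Mellin and Hankel transforms are
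\[
\tilde f_\eta(s)=\int_\BR f(x)\sgn(x)^\eta|x|^{s-1}\nd x,\quad
\check f(y)=\sum_\eta\frac{\sgn(y)^\eta}{4\pi i}\int_{(1/2)}\tilde f_\eta(s)\gamma_\eta(s)|y|^{s-1}\nd s .
\]
For $d\geqslant1$ and $m\neq0$, put $\CW_{d,m}(f)=A(|m|,d)\check f(d^2m)$. Put $\CW_{d,0}=0$ in case (C). In case (E), put
\[
\CW_{d,0}(f)=\sum_\kappa Z_\kappa\,d^{-2\alpha_\kappa}\sigma_\kappa(d)\tilde f_0(1-\alpha_\kappa),
\]
where $\sum_d\sigma_\kappa(d)d^{-s}=\prod_{\kappa'\ne\kappa}\zeta(s+\alpha_{\kappa'})$, and $Z_\kappa$ is the value of this product at $s=1-\alpha_\kappa$. Finally, for any residue $a$ modulo $r$, define
\[
\varPhi_{r,a}(f)=k\sum_{m\ne0}A(k,|m|)\,e\bigg(\frac{m\,\overline{a/k}}{r/k}\bigg)f(k^2m),\qquad k=(a,r).
\]
The same objects for $\Pi'$ carry a prime.

\begin{lem}\label{lem:Vor}
With $f_r(x)=f(r^3x)$, we have
\begin{equation}\label{eq:Vor}
\varPhi_{r,a}(f)=r\sum_{cd=r}d\sum_{m\in\BZ}S(a,m;c)\,\CW_{d,m}(f_r).
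\end{equation}
\end{lem}

\begin{proof}
Let $D(s,a)=k\sum_{m\geqslant1}A(k,m)e(m\overline{(a/k)}/(r/k))(k^2m)^{-s}$. By Miller--Schmid \cite{MS} in case (C), and K{\i}ral--Zhou \cite[Theorem 1.3]{KZ} in both cases, this series continues meromorphically and satisfies, for $\RE s<-1$,
\[
D(s,a)+(-1)^\eta D(s,-a)=\gamma_\eta(s)r^{1-3s}\sum_{cd=r}d\sum_{m\ne0}\sgn(m)^\eta\frac{A(|m|,d)S(a,m;c)}{(d^2|m|)^{1-s}}.
\]
Mellin inversion gives the terms $m\neq0$ of \eqref{eq:Vor}. In case (E) there are also simple poles at $s=1-\alpha_\kappa$. By symmetry, it remains to show that
\begin{equation}\label{eq:res}
\operatorname*{Res}_{s=1-\alpha_1}D(s,a)=Z_1\sum_{cd=r}\frac{S(a,0;c)}{c^{2-3\alpha_1}}\frac{\sigma_1(d)}{d^{1-\alpha_1}}.
\end{equation}

For a prime $p$, put $x=p^{-1+\alpha_1-\alpha_2}$, $y=p^{-1+\alpha_1-\alpha_3}$, and $z=pxy=p^{-1+3\alpha_1}$. Let $h_n$ and $H_n$ be the complete symmetric polynomials in $(x,y)$ and in $(x,y,z)$, with $h_{-1}=H_{-1}=0$. Put $G_n=h_n-xyh_{n-1}$ for $n\geqslant0$, and $G_{-1}=1$.

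Let $(b,c)=1$. In $\sum A(1,m)e(bm/c)m^{-s}$, write $m=m_1m_2m_3$ and split the variables into classes modulo $c$. The $m_1$-sum has a pole exactly when $c\mid m_2m_3$. Hence the residue at $1-\alpha_1$ is the value there of $\sum_{c\mid n}\sigma_1(n)n^{-s}$, namely $Z_1\prod_{p^n\|c}G_n$.

By \eqref{eq:Hecke}, both sides of \eqref{eq:res} are now $Z_1$ times a product over primes. If $p^e\|k$ and $p^n\|r/k$, the local factors are
\[
H_eG_n-xyH_{e-1}G_{n-1}\qquad\text{and}\qquad\sum_{b=0}^ez^bG_{e-b+n}
\]
respectively. Since $G_{n+1}=(x+y)G_n-xyG_{n-1}$ for all $n\geqslant0$, we have $G_{m+n}=h_mG_n-xyh_{m-1}G_{n-1}$. As $H_e=\sum_bz^bh_{e-b}$, the two factors agree.
\end{proof}

Let $\SD=(2\pi i)^{-3}x^{-1}\prod_\kappa(\alpha_\kappa-x\partial_x)$. The Mellin transform of $\SD f$ of parity $\eta$ is $(2\pi i)^{-3}\prod(s-1+\alpha_\kappa)\tilde f_{1-\eta}(s-1)$. By \eqref{eq:Tate}, we also have $\prod(s-1+\alpha_\kappa)\gamma_\eta(s)=(2\pi i)^3\gamma_{1-\eta}(s-1)$. Therefore
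\begin{equation}\label{eq:eigen}
\CW_{d,m}(\SD f)=d^2m\,\CW_{d,m}(f)\qquad\text{for all }m\in\BZ .
\end{equation}

\subsection{Hybrid Large Sieve}

For $C,U\geqslant1$, we have (see \cite{Gal} and \cite[Lemma 6.1]{You})
\begin{equation}\label{eq:LS}
\sum_{c\leqslant C}\ \sumx_{b\,(\mathrm{mod}\,c)}\int_{-U}^U\bigg|\sum_{n\leqslant N}a_ne\Big(\frac{bn}c\Big)n^{iu}\bigg|^2\nd u\ll(C^2U+N)\sum_{n\leqslant N}|a_n|^2 .
\end{equation}

\section{Application of the Kuznetsov Trace Formula}

Let $h$ be of type $(T,M)$. By \eqref{eq:Vbound}, only $k^2m,\,l^2n\leqslant T^{3/2+\ep}$ matter in $\varSigma(h)$. Absorb the factor $V$ into $h$, apply Lemma \ref{lem:Kuz} with $\varUpsilon^2=k^2m/l^2n$ and $C=T^4/kl$, and combine the two signs to select the parity $\delta$. Up to a negligible error,
\[
\varSigma(h)=\varSigma^{\mathrm d}+\varSigma^{\mathrm{od}},
\]
where $\varSigma^{\mathrm d}$ is the diagonal $m=n$. In the off-diagonal, we write the cosine in \eqref{eq:H} as a sum of two exponentials, and let $m$ and $n$ take both signs. Thus
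\begin{equation}\label{eq:od}
\begin{split}
\varSigma^{\mathrm{od}}=\frac1{\pi^2}\sum_{ckl\leqslant T^4}\sum_{m,n\ne0}&A(k,|m|)A'(l,|n|)\frac{S(m,n;c)}c\\
&\cdot e\Big(\frac{k^2m+l^2n}{ckl}\Big)K(k^2m,l^2n;ckl),
\end{split}
\end{equation}
where
\begin{equation}\label{eq:K}
\begin{split}
K(x,y;z)=\frac1{\sqrt{|xy|}}\iint& h(t)\,t\,\varpi(\rho)V\Big(\frac x{\tau^{3/2}},\frac y{\tau^{3/2}}\Big)\\
&\cdot e\Big(\rho\tau+\frac{x(e^\rho-1)+y(e^{-\rho}-1)}z\Big)\nd t\nd\rho .
\end{split}
\end{equation}
As in Lemma \ref{lem:Kuz}, the integral is negligible unless $|x|+|y|\gg zT$.

\begin{lem}\label{lem:diag}
$\varSigma^{\mathrm d}$ equals the part of \eqref{eq:R} that contains the residue, up to $O(T^{1+\ep})$. For $h(t)=w(t/T)$, the error is $o(T)$.
\end{lem}

\begin{proof}
The $t$-integral in $\varSigma^{\mathrm d}$ contains $(k/l)^{-2it}$, so it is negligible unless $|k-l|\leqslant kT^\ep/M$. By \eqref{eq:L2}, the terms $k\ne l$ contribute $O(T^{1+\ep})$. For $M=T$ they are negligible, since $k\leqslant T^{3/4+\ep}$. By \eqref{eq:RS}, the terms $k=l$ give
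\[
\frac1{\pi^2}\iint h(t)\,t\cdot\frac1{2\pi i}\int_{(1)}\CV(s,v)\tau^{3s}\frac{L(1+2s,\Pi\times\Pi')}{\zeta(3+6s)}\frac{\mathrm ds}s\nd v\nd t .
\]
Shift to $\RE s=-1/3$. By \eqref{eq:zeros}, the only pole is $s=0$. The new integral over $s$ and $v$ is $o(1/t)$ by the Riemann--Lebesgue lemma.
\end{proof}

\section{Application of the Voronoi Summation Formula}

Apply Lemma \ref{lem:Luo} to \eqref{eq:od}. Since $1/c=kl/qr$, we obtain
\begin{equation}\label{eq:od2}
\varSigma^{\mathrm{od}}=\frac1{\pi^2}\sum_{qr\leqslant T^4}\frac1{qr}\sum_{a\,(\mathrm{mod}\,r)}(\varPhi_{r,a}\otimes\varPhi'_{r,q-a})\big(K(\cdot,\cdot\,;qr)\big).
\end{equation}
Insert a smooth partition of unity into boxes $|x|\asymp T^{3/2}X_1$, $|y|\asymp T^{3/2}X_2$, with $X_1,X_2\in2^\BZ$. Call a box \emph{essential} for $(q,r)$ if
\begin{equation}\label{eq:ess}
X_1X_2\leqslant T^\ep,\qquad T^{-\ep}\leqslant X_1/X_2\leqslant T^\ep,\qquad qr\leqslant C_0\sqrt T\max\{X_1,X_2\},
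\end{equation}
where $C_0$ is a large constant. The other boxes are negligible.

On each essential box, apply Lemma \ref{lem:Vor} in both variables. For $c,c'\mid r$, orthogonality gives
\[
\sum_{a\,(\mathrm{mod}\,r)}S(a,m;c)S(q-a,n;c')=\mathbf 1_{c=c'}\cdot r\,S(q,m+n;c).
\]
Write $\CW_{d,m,n}=\CW_{d,m}\otimes\CW'_{d,n}$ and $G_{q,r}(x,y)=r^3K(r^3x,r^3y;qr)$, and let $G^{\mathrm e}_{q,r}$ be the sum of the essential pieces of $G_{q,r}$. Up to a negligible error,
\begin{equation}\label{eq:od3}
\varSigma^{\mathrm{od}}=\frac1{\pi^2}\sum_{qcd\leqslant T^4}\frac dq\sum_{m,n\in\BZ}\frac{S(q,m+n;c)}c\,\CW_{d,m,n}(G^{\mathrm e}_{q,cd})=\varSigma^0+\varSigma^\flat,
\end{equation}
where $\varSigma^0$ is the zero frequency $m=n=0$ and $\varSigma^\flat$ is the remaining dual sum.

\section{Analysis of the Hankel Transform}

Let $W(\sigma;x,y)$ be smooth on $(0,\infty)\times(\BR^\times)^2$ and supported on $\sigma\asymp1$. Assume that $W$ and all its $\sigma$-derivatives satisfy \eqref{eq:Vbound}. For $q\geqslant1$ and $\xi>0$, put
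\[
G^W_{q,\xi}(x,y)=\frac1{\sqrt{|xy|}}W\Big(\frac{\xi(y-x)}q;\ \xi^{3/2}x,\ \xi^{3/2}y\Big).
\]
Split this into pieces with $\xi^{3/2}|x|\asymp X_1$ and $\xi^{3/2}|y|\asymp X_2$, using the same partition as before. For $(m,n)\ne(0,0)$, let $F^W_{q,d,m,n}(\xi)$ be the sum of the values of $\CW_{d,m,n}$ on all the pieces.

\begin{lem}\label{lem:Hankel}
Let $(m,n)\ne(0,0)$. The term of $F^W_{q,d,m,n}(\xi)$ indexed by $(X_1,X_2)$, and each of its derivatives with respect to $\log\xi$, is
\[
\ll_A\Big(qd\,(|m|+|n|)\Big(X_1+\frac1{X_1}\Big)\Big(X_2+\frac1{X_2}\Big)(1+\xi)\Big)^{-A}.
\]
If $m+n\ne0$, then $1+\xi$ may be replaced by $\xi+1/\xi$.
\end{lem}

\begin{proof}
The operator $\xi\partial_\xi$ only changes $W$ and the cutoffs, so we may ignore the derivatives. Let $X=\max\{X_1,X_2\}$, $\varDelta=X/\min\{X_1,X_2\}$, and $Z=X/q\sqrt\xi$. The piece vanishes unless $Z\gg1$, and on its support $|x-y|\ll\max\{|x|,|y|\}/Z$.

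Put $\vartheta=x\partial_x$ and $\vartheta_0=x\partial_x+y\partial_y$. Let $\mathscr C$ be the class of functions $G$ with this support such that
\[
\vartheta^a\vartheta_0^b\,G\ll_{a,b}Z^a|xy|^{-1/2}.
\]
Our piece lies in $(\varDelta(1+X))^{-B}\mathscr C$ for every $B$. The support has measure $O(1/Z)$ in logarithmic coordinates. So, by partial integration, the double Mellin transforms of $G\in\mathscr C$ satisfy
\[
\tilde G_{\eta,\eta'}(\tfrac12+iu_1,\tfrac12+iu_2)\ll Z^{-1}(1+|u_1|/Z)^{-2}(1+|u_1+u_2|)^{-2}.
\]
The right side has bounded integral. Hence $\CW_{d,m,n}(G)\ll(d|mn|)^{O(1)}$ if $mn\ne0$. If $mn=0$, trivial estimation gives $(d(|m|+|n|))^{O(1)}$ times a fixed power of $(\xi+1/\xi)(X+1/X)\varDelta$.

Now use \eqref{eq:eigen}. Each of $\SD_x$ and $\SD'_y$ maps $\mathscr C$ into $(\varDelta X^2/q^3)\mathscr C$, because $Z^3/\min\{|x|,|y|\}\asymp\varDelta X^2/q^3$. We therefore gain an arbitrary power of
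\[
\frac{\varDelta X^2}{q^3d^2(|m|+|n|)}.
\]
Since $\sqrt\xi\ll X$, this proves the lemma when $m+n=0$.

Next, write $\SD_x+\SD'_y$ in terms of $\vartheta$ and $\vartheta_0$. The only term of degree three in $\vartheta$ is $(2\pi i)^{-3}(1/y-1/x)\vartheta^3$, and $1/y-1/x\ll1/(Z\min\{|x|,|y|\})$. So this operator saves a further factor $Z$, and maps $\mathscr C$ into $\varDelta X\sqrt\xi\,\mathscr C$. By \eqref{eq:eigen}, it multiplies $\CW_{d,m,n}$ by $d^2(m+n)$. For $m+n\ne0$ we thus gain an arbitrary power of $\varDelta X\sqrt\xi$ as well. This gives the remaining assertions, including the case $mn=0$.
\end{proof}

\begin{lem}\label{lem:limit}
Let $m\ne0$ and $F=F^W_{q,d,m,-m}$. Then $\xi F'(\xi)\to0$ as $\xi\to0$.
\end{lem}

\begin{proof}
As $(\xi\partial_\xi)^2F$ is bounded, it suffices to show that $F$ has a limit at $0$. By Lemma \ref{lem:Hankel}, we may treat a single piece $G$. For small $\xi$, it is supported on $xy>0$. On each of these two quadrants, put $|x|=\xi^{-3/2}e^a$ and $y=xe^{\sqrt\xi b}$. As a function of $(a,b)$, the product $\sqrt{|xy|}\,G$ converges in $C_c^\infty(\BR^2)$ as $\xi\to0$. Let $\hat G_\xi(u,u')$ be its Fourier transform.

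In the double Hankel transform, substitute $u=u_1+u_2$ and $u'=\sqrt\xi\,u_2$. It becomes a fixed linear combination of the integrals
\[
\iint\hat G_\xi(u,u')\,|d^2m|^{iu}\,\xi^{-3iu/2}\,\gamma_\eta\Big(\frac12+iu-\frac{iu'}{\sqrt\xi}\Big)\gamma'_{\eta'}\Big(\frac12+\frac{iu'}{\sqrt\xi}\Big)\nd u\nd u' .
\]
The product $\gamma_\eta\gamma'_{\eta'}$ is bounded. By Stirling's formula, for $u'\ne0$ it is asymptotic to $(|u'|/2\pi\sqrt\xi)^{-3iu}$ times a constant depending only on $\eta,\eta',\sgn u'$. The powers of $\xi$ cancel, and dominated convergence applies.
\end{proof}

\section{Proof of Propositions \ref{prop:long} and \ref{prop:short}}

In view of Lemma \ref{lem:diag} and \eqref{eq:od3}, it remains to treat $\varSigma^0$ and $\varSigma^\flat$.

\subsection{Treatment of the Zero Frequency}

In case (C), $\varSigma^0=0$. In case (E), we show that $\varSigma^0$ equals the part of \eqref{eq:R} that contains the $Y_{I,J}$, up to $o(T)$.

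Restore the inessential boxes, at negligible cost. There are nine terms, and by symmetry we consider the one attached to $\alpha_1,\beta_1$. With $\varsigma=\alpha_1+\beta_1$, it is
\begin{equation}\label{eq:zero}
\frac{Z_1Z_1'}{\pi^2}\sum_{qcd\leqslant T^4}\frac{S(q,0;c)\,\sigma_1(d)\sigma_1'(d)}{q\,c^{4-3\varsigma}\,d^{2-\varsigma}}\iint K(x,y;qcd)\frac{\mathrm dx\nd y}{|x|^{\alpha_1}|y|^{\beta_1}}.
\end{equation}
Put $a=s+iv+\alpha_1$ and $b=s-iv+\beta_1$. Insert \eqref{eq:K} and \eqref{eq:V} with $\RE s=1/4$, and integrate over $x,y$ by \eqref{eq:Tate} (Parseval's formula for the Mellin transform). Since $e^\rho-1$ and $e^{-\rho}-1$ have opposite signs, these two integrals give
\[
\chi_\delta(\tfrac12+a)\chi_\delta(\tfrac12+b)\,(qcd)^{1-a-b}\,|e^\rho-1|^{a-1/2}|1-e^{-\rho}|^{b-1/2}.
\]
By \eqref{eq:zeros}, we may move to $\RE s=1$ without crossing a pole.

The product of the last two factors is $|\rho|^{a+b-1}(1+(a-b)\rho/2+\cdots)$. So its integral against $\varpi(\rho)e(\rho\tau)$ has the asymptotic expansion
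\begin{equation}\label{eq:exp}
\chi_0(1-a-b)\,\tau^{-a-b}\,\varOmega,\qquad\varOmega=1+\frac{i(a^2-b^2)}{4t}+\sum_{2\leqslant n<B}\frac{p_n(a,b)}{t^n}.
\end{equation}
Here the $p_n$ are polynomials, and the error is $O(t^{-B})$ times a polynomial in $|a|+|b|$. We take $B$ large.

On $\RE s=1$, the condition $qcd\leqslant T^4$ may be dropped with error $O(1)$. Since $a+b=2s+\varsigma$, Ramanujan's identities give
\begin{align*}
\sum_{q,c}\frac{S(q,0;c)}{q^{2s+\varsigma}c^{3+2s-2\varsigma}}&=\frac{\zeta(2s+\varsigma)\zeta(2+4s-\varsigma)}{\zeta(3+2s-2\varsigma)},\\
\sum_d\frac{\sigma_1(d)\sigma'_1(d)}{d^{1+2s}}&=\frac{\prod_{\kappa,\nu\ne1}\zeta(1+2s+\alpha_\kappa+\beta_\nu)}{\zeta(2+4s-\varsigma)}.
\end{align*}
The factors $\zeta(2+4s-\varsigma)$ cancel, and $\chi_0(1-a-b)\zeta(a+b)=\zeta(1-a-b)$. Thus \eqref{eq:zero} becomes $\pi^{-2}\iint h(t)\,t\,\mathcal I(v,t)\nd v\nd t$, where
\begin{multline*}
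\mathcal I(v,t)=\frac{Z_1Z_1'}{2\pi i}\int_{(1)}\CV(s,v)\chi_\delta(\tfrac12+a)\chi_\delta(\tfrac12+b)\,\tau^{s-\varsigma}\,\varOmega\\
\cdot\frac{\zeta(1-2s-\varsigma)\prod_{\kappa,\nu\ne1}\zeta(1+2s+\alpha_\kappa+\beta_\nu)}{\zeta(3+2s-2\varsigma)}\frac{\mathrm ds}s .
\end{multline*}
Shift to $\RE(s-\varsigma)=-1$. The new integral contributes $o(T)$, as in Lemma \ref{lem:diag}. By \eqref{eq:zeros}, the only pole is $s=0$. Stirling's formula gives
\begin{equation}\label{eq:Stir}
\chi_\delta(\tfrac12+a+2it)\chi_\delta(\tfrac12+b-2it)=\tau^{-a-b}\Big(1+\frac{i(a^2-b^2)}{4t}+\cdots\Big)
\end{equation}
for $|a|,|b|\leqslant t^{1/3}$, an expansion in powers of $1/t$ with polynomial coefficients. Its first two terms match those of $\varOmega$. So the residue is $\CV(0,v)Y_{\{1\},\{1\}}(v,t)$, up to an error that contributes $O(T^\ep)$. This proves the claim.

\begin{remark}
Without the first two sets of zeros in \eqref{eq:zeros}, the poles at $a=b=1/2$ would produce a large term, and so would the Eisenstein part of $\varSigma(h)$. These are the terms in the `Eisenstein--Kloosterman' cancellation of \cite{Luo1,QQ}. The zeros remove them from both sides.
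\end{remark}

\subsection{Treatment of the Dual Sum on Long Intervals}

Let $h(t)=w(t/T)$. Put $\xi=r^2/T$ and
\[
W(\sigma;x,y)=\sigma\,w(\pi\sigma)\,V(x/\sigma^{3/2},y/\sigma^{3/2}).
\]
After substituting $\tau=T\sigma$ and replacing $\rho$ by $\rho/T$ in \eqref{eq:K}, we have
\[
G_{q,r}(x,y)=\frac{\pi^2T}{\sqrt{|xy|}}\iint W(\sigma;\xi^{3/2}x,\xi^{3/2}y)\,\varpi\Big(\frac\rho T\Big)e\Big(\rho\sigma-\frac{\rho\,\xi(y-x)}q+\psi\Big)\nd\sigma\nd\rho,
\]
where
\[
\psi=\frac{\xi^{3/2}}{qr\sqrt T}\sum_{n\geqslant2}\frac{(x+(-1)^ny)\rho^n}{n!\,T^{n-2}}.
\]
The $\sigma$-integral decays rapidly in $\rho$, and $\xi^{3/2}x,\,\xi^{3/2}y\ll T^\ep$ on the essential boxes. We may therefore replace $e(\psi)$ by a Taylor polynomial of large degree, remove $\varpi$, and apply Fourier inversion. On these boxes,
\[
G_{q,r}=\pi^2T\Big(G^W_{q,\xi}+\sum_\iota\epsilon_\iota\,G^{W_\iota}_{q,\xi}\Big)+O(T^{-A}),\qquad\epsilon_\iota\ll\frac1{r\sqrt T}.
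\]
The sum is finite, the $\epsilon_\iota$ do not depend on $x,y$, and each $W_\iota$ has the form $x^ay^b\partial_\sigma^eW$. The error bound holds for any fixed number of derivatives, so by \eqref{eq:eigen} the error is negligible in \eqref{eq:od3}.

By Lemma \ref{lem:Hankel}, we may add the inessential pieces of the functions on the right, and drop the condition $qcd\leqslant T^4$. By the same lemma and $|S(q,m+n;c)|\leqslant c$, the $W_\iota$ contribute $O(\sqrt T\log T)$. Hence
\begin{equation}\label{eq:flat}
\varSigma^\flat=T\sum_{q,d}\frac dq\sum_{(m,n)\ne(0,0)}\sum_c\frac{S(q,m+n;c)}cF^W_{q,d,m,n}\Big(\frac{c^2d^2}T\Big)+O(\sqrt T\log T).
\end{equation}
The functions $F=F^W_{q,d,m,n}$ do not depend on $T$, and they decay rapidly in $q,d,m,n$.

If $m+n\ne0$, apply Lemma \ref{lem:Kl} with $U=T/d^2$. By Lemma \ref{lem:Hankel} and dominated convergence, these terms add up to $T\sum_j(c_j^+T^{it_j}+c_j^-T^{-it_j})+o(T)$, with $c_j^\pm\ll t_j^{-A}$.

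If $m+n=0$, the prime number theorem gives
\[
E_q(y)=\sum_{c\leqslant y}\frac{S(q,0;c)}c=\sum_{e\mid q}\sum_{c\leqslant y/e}\frac{\mu(c)}c\ll\frac q{\log^22y}.
\]
By partial summation, the $c$-sum in \eqref{eq:flat} equals
\[
-2\int_1^\infty E_q(y)\,(\xi F')\Big(\frac{y^2d^2}T\Big)\frac{\mathrm dy}y .
\]
This is $O(q\sup|\xi F'|)$, and it tends to $0$ by Lemma \ref{lem:limit}. So these terms contribute $o(T)$, and Proposition \ref{prop:long} follows.

\subsection{Treatment of the Dual Sum on Short Intervals}

We prove that $\varSigma^\flat\ll T^{3/2+\ep}$ for $h$ of type $(T,M)$. The argument is modelled on \cite{You,Qi}; the double use of Plancherel's theorem also appears in \cite{Li}. We suppress factors $T^\ep$.

Fix $q$, a dyadic range $r\asymp R$, and an essential box $|x|,|y|\asymp N$. By \eqref{eq:ess}, $N\ll T^{3/2}$ and $qR\ll N/T$. Open $V$ by \eqref{eq:V} on $\RE s=\ep$; we may assume $s,v\ll1$. The $t$-integral in \eqref{eq:K} is $O(MT)$, and it is negligible unless $\rho\ll1/M$. What remains is
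\[
f(x)e(\theta x)\cdot f^*(y)e(\theta^*y),\qquad\theta=\frac{e^\rho-1}{qr},\quad\theta^*=\frac{e^{-\rho}-1}{qr}.
\]
The weights $f,f^*$ do not depend on $r$ or $\rho$, are supported on $|x|\asymp N$, and satisfy $x^af^{(a)}(x)\ll N^{-1/2}$. Note that $\mathrm d\rho/qr\asymp|\mathrm d\theta|\asymp|\mathrm d\theta^*|$, and that $\theta,\theta^*\ll Z/N$ with $Z=N/qRM\gg1$.

First take the terms with $mn\ne0$. Let $\varPhi^1_{r,a}(\theta)$ be the part $m\ne0$ of \eqref{eq:Vor} for the function $f(x)e(\theta x)$. By Cauchy's inequality in \eqref{eq:od2}, it suffices to bound $MT\mathcal J$ and its analogue for $\Pi'$, where
\[
\mathcal J=\sum_{r\asymp R}\ \sum_{a\,(\mathrm{mod}\,r)}\int_{\theta\ll Z/N}|\varPhi^1_{r,a}(\theta)|^2\nd\theta .
\]
By \eqref{eq:eigen}, we may truncate at $d^2|m|\ll N'=R^3Z^3/N$. By partial integration, we may restrict the variable $s=1/2+iu$ of the Hankel transform to $u\ll Z$. For any $B\in L^2(\BR)$, Plancherel's theorem, first in $\theta$ and then in $\log|x|$, gives
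\[
\int_\BR\bigg|\int_\BR B(u)\int_\BR f(x)e(\theta x)\sgn(x)^\eta|x|^{-1/2+iu}\nd x\nd u\bigg|^2\nd\theta\ll\frac1N\int_\BR|B(u)|^2\nd u .
\]
Together with orthogonality in $a$, this shows that
\[
\mathcal J\ll\frac1N\sum_d\sum_{c\ll R/d}\ \sumx_{b\,(\mathrm{mod}\,c)}\int_{u\ll Z}\bigg|\sum_{1\leqslant m\ll N'/d^2}\frac{A(m,d)}{m^{1/2-iu}}e\Big(\frac{bm}c\Big)\bigg|^2\nd u\ll\frac{R^2Z+N'}N,
\]
by \eqref{eq:LS} and \eqref{eq:L2}. Since $M\geqslant\sqrt T$,
\[
MT\mathcal J\ll\frac{TR}q+\frac{TN}{q^3M^2}\ll\frac{T^{3/2}}{q^2}.
\]

Now let $m=0\ne n$; the case $n=0\neq m$ is symmetric. The factor $\CW_{d,0}$ is negligible unless $\theta\ll1/N$, and then $\CW'_{d,n}$ is negligible unless $d^2|n|\ll R^3/N$. As $R^3/N\ll1/q^3$, this forces $q,d,n\ll1$ and $N\ll R^3$. Both factors are then $O(R^{-3/2})$. With the trivial bound for $S(q,n;c)$, the $a$-sum in \eqref{eq:od2} is $O(R)$. So these terms contribute
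\[
\ll\frac{MTR^2}N\ll\frac{MN}T\ll T^{3/2}.
\]
Summing over $q$, $R$, and the boxes proves Proposition \ref{prop:short}.

\section{Proof of the Theorems}\label{sec:end}

\subsection{Approximate Functional Equation}

Put
\[
L_j(s,v)=L(\tfrac12+s+iv+it_j,\Pi\times u_j)\,L(\tfrac12+s-iv-it_j,\Pi'\times u_j),
\]
and let $L_j^*$ be the same product for the pair $(\tilde\Pi',\tilde\Pi)$, whose parameters are $(-\beta,-\alpha)$. These functions are entire. The two root numbers $(-1)^\delta$ cancel in the functional equation, which reads
\[
L_j(s,v)=\prod_\kappa\mathcal X(s+iv+\alpha_\kappa,t_j)\prod_\nu\mathcal X(s-iv+\beta_\nu,-t_j)\cdot L_j^*(-s,v).
\]
The function $\varLambda_\alpha(z)=\prod_\kappa\cos\pi(z+\alpha_\kappa)\,\Gamma_\BR(\frac12+\delta+z+\alpha_\kappa)$ is entire, and
\[
\varLambda_\alpha(z)\prod_\kappa\chi_\delta(\tfrac12+z+\alpha_\kappa)=\varLambda_{-\alpha}(-z).
\]
Let $g(v)=g_0(v)\prod\cos\pi(\alpha_\kappa+iv)\prod\cos\pi(\beta_\nu-iv)$. In case (C) this is the weight of Theorem \ref{thm:cusp}, since $\{\bar\alpha_\kappa\}=\{-\alpha_\kappa\}$. Put $Q(s)=1$ in case (C). In case (E), much as in \cite{CIS,CL1}, put $Q(s)=\prod_{\kappa,\nu}(1-4s^2/(\alpha_\kappa+\beta_\nu)^2)$. Then
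\begin{align*}
\CV(s,v)&=e^{s^2}Q(s)g(v)\frac{\varLambda_\alpha(s+iv)\varLambda_\beta(s-iv)}{\varLambda_\alpha(iv)\varLambda_\beta(-iv)},\\
\CV^*(s,v)&=e^{s^2}Q(s)g(v)\frac{\varLambda_{-\beta}(s+iv)\varLambda_{-\alpha}(s-iv)}{\varLambda_\alpha(iv)\varLambda_\beta(-iv)}
\end{align*}
are admissible for $(\Pi,\Pi')$ and $(\tilde\Pi',\tilde\Pi)$ respectively. They are entire because the cosines in $g$ cancel those in the denominators. A contour shift gives, with $t=t_j$,
\begin{equation}\label{eq:AFE}
g(v)L_j(0,v)=\frac1{2\pi i}\int_{(1)}\big(\CV(s,v)L_j(s,v)+\CV^*(s,v)\,\varXi(s,v,t)L_j^*(s,v)\big)\tau^{3s}\frac{\mathrm ds}s,
\end{equation}
where
\[
\varXi(s,v,t)=\tau^{-6s}\prod_\kappa\chi_\delta(\tfrac12-s+iv+\alpha_\kappa+2it)\prod_\nu\chi_\delta(\tfrac12-s-iv+\beta_\nu-2it).
\]
Up to a negligible error, \eqref{eq:AFE} also holds with $\lambda_t$ in place of $\lambda_j$ and $\delta=0$. Indeed, in case (E) the poles that do not depend on $t$ are cancelled by \eqref{eq:zeros}, and the others have $|s|+|v|\gg t$.

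By \eqref{eq:Stir}, we may replace $\varXi$ by a finite sum $1+\sum_{n\geqslant1}\varXi_n(s,v)t^{-n}$, where the $\varXi_n$ are polynomials. Each $\CV^*\varXi_n$ is admissible, and $(T/t)^nh(t)$ is a weight of the same kind as $h$.

\subsection{Proof of Theorems \ref{thm:sixth}, \ref{thm:cusp}, and \ref{thm:short}}

Let $\mathcal M(h)$ be the sum of $\sum_j^\delta\omega_jh(t_j)\int g(v)L_j(0,v)\nd v$ and its Eisenstein counterpart. By \eqref{eq:AFE} and \eqref{eq:RS}, $\mathcal M(h)$ is, up to $O(1)$, a finite combination of sums $\varSigma$ with coefficients $T^{-n}$, $n\geqslant0$. We apply Propositions \ref{prop:long} and \ref{prop:short} to each of them and collect the main terms.

In case (C), $\varXi(0,v,t)=1$ and $\CV(0,v)=\CV^*(0,v)=g(v)$. So the residues in \eqref{eq:R}, integrated over $v$, add up to $a_1\log t+a_0+a_{-1}/t+O(t^{-2})$, with $a_1$ as stated. This proves Theorem \ref{thm:cusp}.

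In case (E), the first half of \eqref{eq:AFE} gives the terms $g(v)Y_{I,J}$ with $|I|\leqslant1$. In the second half,
\[
\CV^*(0,v)\,\varXi(0,v,t)=g(v)\prod_\kappa\mathcal X(\alpha_\kappa+iv,t)\prod_\nu\mathcal X(\beta_\nu-iv,-t).
\]
As $\mathcal X(z,t)\mathcal X(-z,-t)=1$, this half gives the terms with $|I|\geqslant2$. So the main term of $\mathcal M(h)$ is
\begin{equation}\label{eq:main}
\frac1{\pi^2}\iint h(t)\,t\,g(v)Y(v,t)\nd v\nd t .
\end{equation}

To remove the shifts, take $\alpha=(z,0,-z)$ and $\beta=(9z,-3z,-6z)$, and average over the circle $|z|=\ep$. Both $\mathcal M(h)$ and \eqref{eq:main} are holomorphic in $z$ on the disc, so their means are their values at $z=0$. All our $O$-estimates are uniform on the circle. In particular, the error in Proposition \ref{prop:long} is uniformly $O(T)$, and its mean is $o(T)$ by dominated convergence.

By \eqref{eq:Stir} and Cauchy's formula, at $\alpha=\beta=0$ we have
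\[
Y(v,t)=Y_0(\log t,v)+Y_1(\log t,v)/t+O\big((1+|v|)^{O(1)}t^{-2+\ep}\big),
\]
with $Y_0,Y_1$ polynomials in $\log t$. The substitution $(\alpha,\beta,v)\to(\beta,\alpha,-v)$ permutes the leading terms of the $Y_{I,J}$ and changes the sign of $a^2-b^2$ in \eqref{eq:Stir}. Hence $Y_1$ is odd in $v$. Since $g$ is now even, \eqref{eq:P} follows. The polar part of $\mathcal Z$ is the same as for the sixth moment of $\zeta(s)$, and the arithmetic factor is $1/\zeta(3)$. By \cite[\S2.7]{CFKRS}, $Y_0$ therefore has leading term $42\log^9t/(9!\,\zeta(3))$. Finally, the Eisenstein part of $\mathcal M(w(\cdot/T))$ is $(1-\delta)\mathcal E(T)$. This proves Theorem \ref{thm:sixth}.

For Theorem \ref{thm:short}, majorize and minorize the condition $t_j\leqslant T$ by smooth functions with a transition of length $\sqrt T$. Each is a sum of $O(\log T)$ weights of types $(T',M')$ with $T'\ll T$. Their Eisenstein contribution is $O(T^{3/2+\ep})$, by the standard bound $\int_{-T}^T|L(1/2+it,\Pi)|^2\nd t\ll T^{3/2+\ep}$. Since $g\geqslant0$, the theorem follows from Proposition \ref{prop:short} and the main terms above.

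\subsection{Proof of Corollary \ref{cor}}

Theorem \ref{thm:sixth} gives $R_\delta(T)=-(1-\delta)\mathcal E(T)+O(T)$. For large $t$ we have $\log^{-2}t\ll\omega(t)\ll\log^2t$. So, for suitable constants $0<c_1<c_2<c_3$,
\[
\frac1{\log^2T}\int_{c_1T}^{c_2T}|\zeta(\tfrac12+it)|^6\nd t\ll\mathcal E(T)\ll\log^2T\int_0^{c_3T}|\zeta(\tfrac12+it)|^6\nd t .
\]
This proves the equivalence. The integral on the left is $\gg T\log^9T$ by \cite{Ram}. The one on the right is $\ll T^{5/4+\ep}$, by H\"older's inequality, the fourth moment, and Heath-Brown's bound $T^{2+\ep}$ for the twelfth moment \cite{HB}.

\end{document}
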